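\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sD}{\mathsf D}
\newcommand{\sB}{\mathsf B}
\newcommand{\sX}{\mathsf X}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\eps}{\varepsilon}

\title{The characteristic polynomial of sums of random permutations\\ and regular digraphs inside the spectrum}
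\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A_n$ be a sum of $d\ge2$ independent uniform permutation matrices, with $d$ fixed. We prove that $\log|\det(A_n-z)|$, minus $n$ times the logarithmic potential of the oriented Kesten--McKay law, converges without normalization to a random generalized function inside the spectral disk. The limit is an explicit log-correlated Poisson field. Consequently, smooth linear eigenvalue statistics in the bulk have fluctuations of order one and converge in law, also for uniform random regular digraphs.
\end{abstract}
\maketitle

\section{Introduction}

Let $A=A_n=P^{(1)}+\dots+P^{(d)}$ be a sum of independent uniform $n\times n$ permutation matrices, with eigenvalues $\lambda_1,\dots,\lambda_n$. It is the adjacency matrix of a random $d$-regular directed multigraph. The degree $d\geq 2$ is fixed throughout.

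\subsubsection*{The limiting density}
The eigenvalues of random regular digraphs follow the oriented Kesten--McKay law
\[
\varrho_d(z)=\frac{d^2(d-1)}{\pi(d^2-|z|^2)^2}\mathbf 1_{|z|<\sqrt d}.
\]
This was a long-standing conjecture \cite{BC}, recently proved by He and Huang \cite{HH}. Their theorem determines the sums $\sum_i f(\lambda_i)$ up to an error $o(n)$.

\subsubsection*{Fluctuations}
Coste, Lambert and Zhu \cite{CLZ} identified the limit of the characteristic polynomial \emph{outside} the disk, and thereby the fluctuations of $\sum_if(\lambda_i)$ for holomorphic $f$. They left open the fluctuations for general test functions, and the definition of the generalized function that should describe $\log|\det(A-z)|$ \emph{inside} the disk \cite[Sections 2.3 and 3.1]{CLZ}. There the logarithm is sensitive to the smallest singular values of $A-z$, and a discrete model of bounded degree offers no smoothing.

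\subsubsection*{Our contributions}
We solve both problems in the bulk. Let $\Omega=\{|z|<\sqrt d\}$ if $d\ge3$ and $\Omega=\{0<|z|<\sqrt2\}$ if $d=2$.

\begin{theorem}[linear statistics]\label{thm:lin}
Let $A_n$ be one of the following:
\begin{enumerate}
\item[(i)] the sum of $d\ge2$ independent uniform permutation matrices;
\item[(ii)] the same sum, conditioned to have no loop and no multiple edge;
\item[(iii)] the adjacency matrix of a uniform simple $d$-regular digraph, $d\ge3$.
\end{enumerate}
For every $f\in C_c^2(\Omega)$, the random variable $\sum_{i=1}^nf(\lambda_i)-n\int f\varrho_d$ converges in law. In case (i) the limit is $\frac1{2\pi}\Psi(\Delta f)$, where $\Psi$ is the Poisson field of Definition~\ref{def:field}. In the other cases only the intensities of the Poisson variables change.
\end{theorem}

The support of $f$ may cross the real axis. We do not treat test functions whose support meets the edge $|z|=\sqrt d$.

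\subsection*{Related work}
The dense counterparts of Theorem~\ref{thm:lin} are due to Rider and Vir\'ag \cite{RV} for the Ginibre ensemble, and to Cipolloni, Erd\H os and Schr\"oder \cite{CES1,CES2} for iid entries. Those limits are Gaussian. For undirected regular graphs, Poissonian limits were found in \cite{DJPP,JP}. A local law for the singular values of $A-z$ is proved in \cite{AD}.

Several of our tools have predecessors. Writing a determinant as a product of pivots recalls \cite{BHNY}. The entropy method for almost eigenvectors is due to Backhausz and Szegedy \cite{BS}. He, Huang and Wang \cite{HHW} made it quantitative through a chaos expansion, and conjugated Gaussian rotations by a switching, to prove bulk universality for undirected regular graphs (see also \cite{OAI}). Sections~\ref{sec:waves} and~\ref{sec:sph} use both ideas in another setting. Comparing forward and reverse paths of transpositions, as we do in Section~\ref{sec:wells}, is also the basis of the least singular value bound in \cite{HH}.

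\section{Main Results}

\subsection{The field inside the disk}
For $z\in\Omega$ put
\[
p=\frac{d-|z|^2}{d^2-|z|^2}\in(0,\tfrac12),\qquad q=1-p,\qquad s=\sqrt{pq},\qquad \gamma=\sqrt{p/q}.
\]
The logarithmic potential $U$ of $\varrho_d$ is given on $\Omega$ by $2U=\log d+(d-1)\log q$. We study
\[
\Psi_n(z)=\log|\det(A_n-z)|-nU(z),\qquad \Psi_n(\phi)=\int\phi\,\Psi_n ,
\]
where $\phi$ is real, bounded, measurable and compactly supported in $\Omega$.

Let $\mathcal W$ be the set of nonempty cyclically reduced words in $d$ letters and their inverses, up to rotation and inversion. For $w\in\mathcal W$, let $j_w$ be the largest $j$ such that $w$ is a $j$th power. Let $i_+,i_-,i_0$ count the cyclically consecutive pairs of letters of $w$ with exponents $(+,+)$, $(-,-)$, $(+,-)$. Set
\[
a_w(z)=(z/d)^{i_+}(\bar z/d)^{i_-}(-\gamma^2)^{i_0},\qquad
\mathfrak D(\alpha,\beta)=(1-\beta)^{d-1}\big(|1-d\alpha|^2-(d-1)^2\beta\big).
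\]
Inverting $w$ conjugates $a_w$, so $|1-a_w|$ is well defined.

\begin{definition}\label{def:field}
Let $N_w\sim\mathrm{Poisson}(1/j_w)$, $w\in\mathcal W$, be independent. We define
\[
\Psi(\phi)=\int\phi\,\mathfrak m+\sum_{w\in\mathcal W}\Big(N_w-\frac1{j_w}\Big)\int\phi\log|1-a_w|,\qquad
\mathfrak m(z)=\frac14+\sum_{j\ge1}\frac1{2j}\log\mathfrak D\big((z/d)^j,(-\gamma^2)^j\big).
\]
\end{definition}

Label the edges coming from $P^{(a)}$ by the letter $a$, and let $N_w^{(n)}$ count the cycles of the digraph, not necessarily directed, that read $w$. These counts converge jointly, in law and in moments, to the $N_w$ \cite{DJPP,JP}.

\begin{theorem}\label{thm:main}
For every $\phi$ as above and every $\eps>0$,
\begin{equation}\label{eq:main}
\lim_{R\to\infty}\limsup_{n\to\infty}\P\Big(\Big|\Psi_n(\phi)-\int\phi\,\mathfrak m-\sum_{|w|\le R}\Big(N^{(n)}_w-\frac1{j_w}\Big)\int\phi\log|1-a_w|\Big|>\eps\Big)=0 .
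\end{equation}
In particular $\Psi_n(\phi)\to\Psi(\phi)$ in law, jointly for finitely many $\phi$ and jointly with the cycle counts.
\end{theorem}

\subsection{Log-correlated structure of the limit}
\begin{prop}\label{prop:field}
The series defining $\Psi(\phi)$ converges in $L^2$. Up to continuous functions, the mean of $\Psi$ is $\frac12\log|\Im z|$ and its covariance kernel is $-\frac12\log|z-z'|-\frac12\log|z-\bar z'|$.
\end{prop}

These are the singularities of the real Ginibre ensemble, although $\Psi$ is infinitely divisible with no Gaussian part. On the circle $|z|=\sqrt d$ we have $\gamma=0$ and $z/d=1/\bar z$. Only directed cycles survive there, with the weights that they carry in the exterior field of \cite{CLZ}.

\section{Outline of the paper}

\subsection{Proof strategy}
We reveal $P^{(d)}$ one edge at a time. This performs a random Gaussian elimination and writes $2\Psi_n(z)$ as a sum of logarithms of pivots (Section~\ref{sec:elim}). Let $k$ be the number of edges not yet revealed.
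\begin{itemize}
\item[(i)] The steps with $k\ge\delta n$ produce the Poisson field.
\item[(ii)] The steps with $1\ll k\le\delta n$ decorrelate in $z$ (Section~\ref{sec:chain}) and vanish after integration against $\phi$.
\item[(iii)] The last steps converge to independent spherical ensembles at distinct points $z$ (Sections~\ref{sec:waves} and~\ref{sec:sph}). They produce the constant $\frac14$.
\item[(iv)] Rare regions where $\Psi_n$ is very negative must be excluded, since a single Jordan block of size $\sqrt n$ could alter the limit. We show that such a region leaves a trace after any fixed number of transpositions, which makes it unlikely (Section~\ref{sec:wells}).
\end{itemize}
The pieces are assembled in Section~\ref{sec:proof}.

\subsection{Notational preliminaries}
All points $z,z'$ lie in a fixed compact subset of $\Omega$, on which the constants $c,C$ may depend. Discarding a null set, we take them transcendental, so that they are never eigenvalues. For a finite set $S$, let $\cH_S$ be the space of vectors supported on $S$ with zero sum. Operators on such spaces are extended by zero when we speak of their entries. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm and $\sX=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Distances between laws on a compact space refer to a fixed metric for weak convergence. Integer parts are omitted.

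\section{Random Gaussian elimination}\label{sec:elim}

\subsection{Determinants and projections}
Consider a set $\mathrm r$ of $k$ rows and a set $\mathrm c$ of $k$ columns. Let $\cH=\cH_{\rm r}\oplus\cH_{\rm c}$, $\sD=\operatorname{diag}(q,p)$ and $\mathsf S=\operatorname{diag}(1,-1)$. To a subspace $V\subset\cH$ of dimension $k-1$, with orthogonal projection $Q$, we associate the \emph{state} $E=(Q-\sD)/s$. On $\cH$ it satisfies
\begin{equation}\label{eq:ward}
\|E\|\le C,\qquad\tr E=0,\qquad E^2=1-\tfrac{q-p}s\operatorname{diag}(E_{\rm rr},-E_{\rm cc}).
\end{equation}
Suppose $V=\{(-\sqrt q\,Tv,\sqrt p\,v)\}$ for a map $T:\cH_{\rm c}\to\cH_{\rm r}$. With $M=p+qT^*T$ and $\tilde M=p+qTT^*$, the blocks are $E_{\rm rr}=\gamma(1-\tilde M^{-1})$, $E_{\rm rc}=-TM^{-1}$ and $E_{\rm cc}=\gamma(M^{-1}-1)$. Such graphs are dense, and inequalities proved for them extend to all $V$.

For a bijection $\pi$ from columns to rows let $\Pi=\left(\begin{smallmatrix}0&\pi\\ \pi^*&0\end{smallmatrix}\right)$. The isometry $\iota v=(\sqrt q\,\pi v,\sqrt p\,v)$ has $\iota\iota^*=\sD+s\Pi$. Since $V^\perp=\{(\sqrt p\,v,\sqrt q\,T^*v)\}$,
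\begin{equation}\label{eq:angles}
\mathsf G:=\iota^*(1-Q)\iota=s^2(T+\pi)^*\tilde M^{-1}(T+\pi),\qquad |\det(\Pi-E)|=\frac{|\det(T+\pi)|^2}{\det M}.
\end{equation}
For the second identity, note that $|\det(\iota\iota^*-Q)|$ and $\det\mathsf G$ both equal the product of the squared sines of the principal angles between $V$ and the range of $\iota$.

The exterior powers of the standard representation of $S_k$ are irreducible and pairwise inequivalent. Schur orthogonality therefore gives, for uniform $\pi$,
\begin{equation}\label{eq:second}
\E|\det(T+\pi)|^2=\sum_j\binom{k-1}j^{-1}e_j(TT^*)=k\int_0^1\det\big(t+(1-t)TT^*\big)\,dt,
\end{equation}
where $e_j$ is the elementary symmetric function. The same formula holds for a Haar unitary \cite{FK}. The middle expression is at least $\det(t+(1-t)TT^*)$ for each $t\in[0,1]$. In the other direction, $\det Y\le e^{\tr(Y-1)}$ for $Y\geq0$ yields
\begin{equation}\label{eq:concave}
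\det\big(t+(1-t)TT^*+\eta\tilde M\big)\le\det M\cdot\exp\big(C|\tr E_{\rm rr}|+k\eta\big)\qquad(\eta\ge0).
\end{equation}

\subsection{One step}
We start at level $k=n$ with $T=B:=P^{(1)}+\dots+P^{(d-1)}-z$ and $\pi=P^{(d)}$, and put $Z=\det M$. At level $k$ there are $k$ \emph{open} rows and columns. We choose an open row $x$ and an open column $y$ uniformly and independently, and declare $\pi(y)=x$. This generates a uniform $\pi$ together with a uniform ordering of its edges. Let $\E_k$ denote the average over $(x,y)$.

Let $\sB$ have as its two columns the normalized projections of $e_x,e_y$ on $\cH$. The orthogonal complement of its range is the space $\cH^+$ of the next level, with projection $P^+$. Put
\begin{equation}\label{eq:step}
E^+=P^+(E+\Lambda)P^+,\qquad\Lambda=E\sB(\sX-\sB^*E\sB)^{-1}\sB^*E,\qquad\Delta_k=\log|\det(\sX-\sB^*E\sB)| .
\end{equation}
Then $\Pi^+-E^+$ is a Schur complement of $\Pi-E$.

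\begin{lemma}
The pivot $\sX-\sB^*E\sB$ is invertible, and $E^+$ is the state of the subspace $V^+=P^+\{v\in V:\sB^*v\in\C(\sqrt q,\sqrt p)\}$.
\end{lemma}
\begin{proof}
Up to the factor $s$, the pivot is $P_0-\sB^*Q\sB$, where $P_0$ projects on $(\sqrt q,\sqrt p)$. Suppose it kills $u_1+u_0$, with $P_0u_1=u_1$ and $P_0u_0=0$. Pairing with $u_1-u_0$ and taking real parts gives $\|(1-Q)\sB u_1\|^2+\|Q\sB u_0\|^2=0$. Then $\sB u_1$ and $\sB u_0$ lie in $\ker(\Pi-E)$, which is trivial by \eqref{eq:angles} and induction. Next, substitution shows that $\sD+sE^+$ fixes $V^+$ and kills $P^+\{v\in V^\perp:P_0\sB^*v=0\}$. Both spaces have dimension at least $k-2$, by the invertibility just proved.
\end{proof}

Writing $F_k=\log|\det(\Pi-E)|$ at level $k$, we obtain the basic decomposition
\begin{equation}\label{eq:decomp}
2\Psi_n=\big[\log|d-z|^2-2U\big]+\big[\log Z-2(n-1)U\big]+\sum_{j>k}\Delta_j+F_k .
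\end{equation}
The first bracket comes from the trivial eigenvalue and equals $\log\mathfrak D(z/d,-\gamma^2)$.

Index the edges of $\pi$ by their columns. Let $\cG=(A-z)^{-1}\pi$, and let $\cG_S$ be its compression to $\cH_S$. By the lemma, when $S$ is the set of open edges,
\begin{equation}\label{eq:VS}
V=\big\{(\sqrt q\,\xi,\sqrt p\,\zeta):\ \zeta=\cG_Sr,\ \xi=\zeta-r,\ r\in\cH_S\big\},\qquad
F_{|S|}=-\log\det\big((\cG_S-q)^*(\cG_S-q)+s^2\big).
\end{equation}
Replacing $z$ by $\bar z$ conjugates $E$. Replacing $A-z$ by its adjoint replaces $(\sD,E,\cG)$ by $(1-\sD,E^L,\cG^*)$, where $E^L=-\mathsf SE\mathsf S$. The matrix $E^L$ also evolves by \eqref{eq:step}.

\subsection{The initial state}
Let $\Gamma$ be the bipartite graph on all rows and columns with an edge of colour $a$ for each nonzero entry of $P^{(a)}$, and an edge of colour $0$ between row $i$ and column $i$. Let $\Gamma_k$ be $\Gamma$ without the $k$ open edges. We weight the oriented edges as follows:
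\[
\text{colour }a\ge1:\ \ \gamma\ \text{ from a row},\ -\gamma\ \text{ from a column};\qquad
\text{colour }0:\ \ -\frac z{d\gamma}\ \text{ from a row},\ \ \frac{\bar z}{d\gamma}\ \text{ from a column}.
\]
Let $\omega(\mathsf p)$ be the product of the weights along a non-backtracking path $\mathsf p$. A cycle reading $w$ has weight $a_w$ or $\bar a_w$. Set $E(\mathsf p)=-\gamma\omega(\mathsf p)$ if $\mathsf p$ starts at a row, and $E(\mathsf p)=\gamma\omega(\mathsf p)$ otherwise. Fix $\theta_0<\theta<1$ with $\theta_0>\sup_z\max(\gamma,|z|/d)$. Then $|E(\mathsf p)|<\theta_0$.

For any state we write
\[
\delta_i=E_{ii},\qquad S_r=\sum_i|\delta_i|^r,\qquad\Sigma=\tr E_{\rm rr},\qquad\cN=1+S_2+|\Sigma|,\qquad\mathsf a=\|E_{\rm rr}\|_2^2/k .
\]
Also put $\varphi_0(a)=\log|1-a|^2+2\Re a$, and let $d(w)$ count the occurrences of the letter $d$ or its inverse in $w$.

\begin{lemma}\label{lem:init}
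At level $n$ the following hold.
\begin{enumerate}
\item[(a)] Suppose that the ball of radius $R$ around $i$ in $\Gamma_n$ is a tree. Up to $o_R(1)+O(1/n)$, the entry $E_{ij}$ equals $E(\mathsf p)$ if $j\neq i$ is joined to $i$ by a path $\mathsf p$ in this ball, and equals $0$ otherwise.
\item[(b)] All moments of $\cN$ and of $\log Z-2(n-1)U$ are bounded.
\item[(c)] There is $\mathsf a_0\in(0,\frac18)$ such that, with probability $1-O(1/n)$, we have $\mathsf a\ge2\mathsf a_0$ and $\|E_{\rm rc}(z)-E_{\rm rc}(z')\|_2^2\ge cn|z-z'|^2$ for all $z,z'$.
\item[(d)] As $n\to\infty$ and then $R\to\infty$, in $L^2$,
\[
\log Z-2(n-1)U-\sum_{|w|\le R,\ d(w)=0}\Big[\Big(N_w^{(n)}-\frac1{j_w}\Big)\log|1-a_w|^2+\frac{\varphi_0(a_w)}{j_w}\Big]\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\mathsf K_t=\left(\begin{smallmatrix}t&-B\\B^*&t\end{smallmatrix}\right)$. Up to $O(1/n)$ in each entry, $E=\gamma\mathsf S(1-\mathsf K_\gamma^{-1}/s)$. Polynomial approximation of the inverse reduces the claim to the covering tree. There, the root entries $g_a$ of the inverse on a branch lacking colour $a$ satisfy
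\[
g_0^{-1}=t+(d-1)g_1,\qquad g_1^{-1}=t+(d-2)g_1+|z|^2g_0 .
\]
For $t=\gamma$ the positive solution is $g_1=\gamma$, $g_0=1/(d\gamma)$. Hence $\mathsf K_\gamma^{-1}$ has diagonal entries $g=s$ and off-diagonal entries $s\,\omega(\mathsf p)$.

(c) The expected number of vertices whose $R$-ball is not a tree is bounded. On the tree $\mathsf a\ge c$, and the entry between row $i$ and column $i$ is $z/d$. The entries have bounded second derivatives in $z$, so the approximation in (a) also holds in $C^1$. This gives (c).

(b) We use the polynomial method of \cite{CGTV}. Let $h$ be a polynomial of degree $l\geq1$, bounded by $1$ on $[0,4d^2]$, and let $\bar h$ be the diagonal entry of $h(BB^*)$ on the tree. Let $Y$ be either $\sum_i(h(BB^*)_{ii}-\bar h)$ or $\sum_i|h(BB^*)_{ii}-\bar h|^2$. For even $m$, $\E(Y/n)^m$ is bounded by $4^m$. It is a combination of probabilities that words of total length $O(l)$ fix uniform points. Summing over the coincidence patterns of the trajectories shows that it is a rational function of $1/n$ of degree $O(l)$, with denominator $\prod_{j\le Cl}(1-j/n)^d$. It vanishes to order $m$ at $0$, since short cycle counts have bounded moments. The Markov brothers' inequality, applied as in \cite[Sections 4 and 6]{CGTV}, gives $\E Y^m\le C_ml^{C_m}$. By Chebyshev expansion, all moments of $Y$ are bounded for analytic $h$, and likewise for $B^*B$.

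It remains to compute the tree value of $\log M$. The weighted Ihara--Bass formula \cite{WF} reads
\[
\det\mathsf K_t=g^{-2n}(1+g_1^2)^{-(d-1)n}(1+|z|^2g_0^2)^{-n}\det(1-\mathcal B_t),
\]
where $\mathcal B_t$ is the non-backtracking matrix of $\Gamma_n$ with the tree weights at parameter $t$. For large $t$ the last factor is $e^{o(n)}$ in probability, so by analyticity the prefactor gives the tree value for all $t>0$. At $t=\gamma$ the prefactor is $q^{-n}e^{2nU}$, as required.

(d) For large $t$ we expand $\log\det(1-\mathcal B_t)$ over closed walks. With probability $1-o(1)$ short cycles are far apart, and each contributes $\log(1-\omega)$ for each of its two orientations. Removing the constant vector amounts to subtracting the same formula with $n=1$, whose walk expansion is $-\sum_w(\omega_w+\omega_{w^{-1}})/j_w$. This proves the analogue of (d) for large $t$. For $\Re t>0$ the rows of the inverse on the tree are square summable, so $\sum_w|\omega_w|^2<\infty$ and $|\omega_w|<1$, locally uniformly. Taking $R\to\infty$ slowly with $n$, the difference in (d) is thus an analytic function of $t$, locally bounded in $L^2$ by (b). Vitali's theorem gives the claim at $t=\gamma$.
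\end{proof}

\section{Estimates along the elimination}\label{sec:chain}

\subsection{The state becomes flat}
Let $\mathfrak n$ be the number of off-diagonal entries of modulus larger than $\theta$. A state at level $k$ is \emph{admissible} if
\[
k\ge k_0,\qquad \cN\le k^{1/100},\qquad\mathsf a\ge\mathsf a_0,\qquad\mathfrak n\le k^{0.99},
\]
where $k_0$ is a large constant. It is \emph{flat} if $\max_{ij}|E_{ij}|\le k^{-1/100}$. A pair $(x,y)$ is \emph{regular} if $|E_{xy}|\le\theta$ and $|\delta_x\delta_y|\le(1-\theta)^2/4$; the pivot then has a bounded inverse. Let $\tau=\tau(z)$ be the largest level at which the state is inadmissible or the chosen pair is irregular. Level $k$ is \emph{live} if $\tau\le k$ and its state is admissible. We write $\E'$ for the expectation restricted to this event, and set
\[
S'_r=\sum_{i\ne j}|E_{ij}|^r,\qquad S''_r=\sum_{i\ne j}(|E_{ij}|-\theta_0)_+^r .
\]

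\begin{prop}\label{prop:flat}
For every $b$ and every sufficiently large $r$, at level $k$,
\[
\P(\tau\ge k)\le C_b(k^{-b}+n^{-0.9}),\qquad\E'\cN^b\le C_b,\qquad\E'S_r'\le C_r\big(k(k/n)^{0.95}+k^{1-r/3}\big).
\]
There is $c_0>0$ such that a level $k\le n^{c_0}$ is live and flat except with probability $C_b(k^{-b}+n^{-0.9})$.
\end{prop}

\begin{proof}
We work at a live level and denote one-step increments by a dot. At an irregular pair we set increments to zero, except that the indices $x,y$ are still removed from $S_r,S_r',S_r''$. Irregular pairs have conditional probability $O(1/k)$. We use repeatedly that the $(x,y)$ entry of a bounded operator has $\E_k$-second moment $O(1/k)$, and has mean zero if the operator acts on $\cH$. In particular $\mathsf e=\|\sB^*E\sB\|$ satisfies $\E_k\mathsf e^2\le C(1+S_2)/k$.

\smallskip\emph{Step 1: one entry.} Put $\mathcal P=|1-E_{xy}|^2-\delta_x\delta_y$ and $\rho_i=|E_{ix}|+|E_{iy}|$. For surviving $i,j$, \eqref{eq:step} gives
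\begin{equation}\label{eq:entry}
\dot E_{ij}=\frac{(1-E_{xy})E_{ix}E_{yj}+(1-E_{yx})E_{iy}E_{xj}+\delta_yE_{ix}E_{xj}+\delta_xE_{iy}E_{yj}}{\mathcal P}+O\Big(\frac{\rho_i+\rho_j}k+\frac1{k^2}\Big).
\end{equation}
Set $\dot E_{ij}=0$ if $i$ or $j$ is removed. Then
\begin{equation}\label{eq:mv}
|\E_k\dot E_{ij}|\le Ck^{-3/2},\qquad\E_k|\dot E_{ij}|^2\le C\cN/k^2 .
\end{equation}
Indeed, each coefficient in \eqref{eq:entry}, including the indicator of regularity, is $1+O(|E_{xy}|+|\delta_x\delta_y|)$. With coefficients $1$, the first two terms have mean $O(k^{-2})$ because the rows of $E$ sum to zero on each side, and the last two have mean $O(\cN/k^2)$. The errors and the second moment are bounded by Cauchy--Schwarz and $\sum_j|E_{ij}|^2\le C$.

\smallskip\emph{Step 2: traces.} For two states $E,E'$ driven by the same pairs, define the Hermitian $2\times2$ matrix
\[
\cT_{\alpha\beta}=\frac1k\sum_{i\in\alpha,\,j\in\beta}E_{ij}\overline{E'_{ij}},\qquad\alpha,\beta\in\{\mathrm r,\mathrm c\}.
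\]
Removing $x,y$ changes $k\cT$ by $-2\cT$ on average. The product of the two terms $E\sB\sX\sB^*E$ and $E'\sB\sX\sB^*E'$ adds $\cT\sX\cT$, by independence of $x$ and $y$. Every other term is bounded by $\mathsf e+\mathsf e'$ or by an $(x,y)$ entry of a bounded operator. Hence
\begin{equation}\label{eq:ricc}
\E_k\dot\cT=\tfrac1k(-\cT+\cT\sX\cT)+O(k^{-4/3}),\qquad\|\dot\cT\|\le C/k .
\end{equation}
For $E'=E$, \eqref{eq:ward} gives $\cT_{\rm rr}=\mathsf a$ and $\cT_{\rm rc}=1-\mathsf a+O(\cN/k)$. So $\mathsf a$ has drift $\mathsf a(1-2\mathsf a)/k+O(k^{-4/3})$. By Azuma's inequality, the probability that it has crossed from $2\mathsf a_0$ down to $\mathsf a_0$ by level $k$ is at most $Ce^{-ck}$.

Similarly, with $Y=E\mathbf 1_{\rm r}E$,
\[
\dot\Sigma=-\delta_x+\delta_yY_{xx}+\delta_xY_{yy}+2\Re Y_{xy}+O(\mathsf e^2+|Y_{xy}|^2+1/k).
\]
Since $\tr E=0$, we get $\E_k\dot\Sigma=-2\mathsf a\Sigma/k+O((1+S_2)/k)$ and $\E_k\dot\Sigma^2\le C(1+S_2)/k$.

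\smallskip\emph{Step 3: the diagonal.} By admissibility and \eqref{eq:ward}, for each $y$, all but $o(k)$ rows $x$ satisfy
\begin{equation}\label{eq:most}
|E_{xy}|+|\delta_x|=o(1),\qquad\max_{i\ne x}|E_{ix}|\le\theta,\qquad\sum_i|E_{ix}|^2=1+o(1),
\end{equation}
and the same holds with $x,y$ exchanged. Up to the error term in \eqref{eq:entry},
\[
\dot\delta_i=\mathcal P^{-1}(\delta_y|E_{ix}|^2+\delta_x|E_{iy}|^2)+O(|E_{ix}E_{iy}|).
\]
Thus $\E_k\sum_i\dot\delta_i^2\le(\theta S_2+C)/k$. The cross terms contribute $O(\sqrt{S_2}/k)$ by \eqref{eq:mv}, and the removal contributes $-S_2/k$. Therefore $\E_k\dot S_2\le(C-cS_2)/k$. Also $\E_k\dot S_2^2\le C(1+S_2)/k$, because $\sum_i\delta_i\dot\delta_i=O(\mathsf e+|(E\operatorname{diag}(\delta)E)_{xy}|+k^{-1/2})$.

The increments of $S_2$ and $\Sigma$ are bounded, so for even $m$,
\[
\E_k(S_2^m)^{\cdot}\le\tfrac1k(C_m-cS_2^m),\qquad\E_k(\Sigma^m)^{\cdot}\le\tfrac1k\big(C_m(1+S_2)^m-c\Sigma^m\big).
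\]
With Lemma~\ref{lem:init}(b), all moments of $\cN$ stay bounded up to and including level $\tau$. So the condition on $\cN$ causes a stop at a level $\geq k$ with probability $O(k^{-b})$.

\smallskip\emph{Step 4: high powers.} We claim that, for large $r$ and $k\ge k_0(r)$,
\begin{align}
\E_k\dot S'_r&\le-1.95\,S_r'/k+k^{-r/3},\label{eq:A}\\
\E_k\dot S_r&\le-0.96\,S_r/k+CS'_r/k^2+k^{-r/3},\label{eq:B}\\
\E_k\dot S''_r&\le-S''_r/k+C(S_r/k+\cN S'_r/k^2).\label{eq:C}
\end{align}
Off-diagonal entries are removed at rate $2/k+O(k^{-2})$, and diagonal entries at rate $1/k$. For the survivors use
\[
|a+v|^r\le|a|^r+r|a|^{r-2}\Re(\bar av)+C_r|a|^{r-2}|v|^2+2|v|^r .
\]
By \eqref{eq:mv} and Young's inequality, the two middle terms add up to an arbitrarily small fraction of the removal, plus $o(k^{-r/3})$. For the last term put $o_x=\sum_{i\ne x}|E_{ix}|^r\le C_r$. Then \eqref{eq:entry} gives
\[
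\sum_{i\ne j}|\dot E_{ij}|^r\le6\frac{|1-E_{xy}|^r}{\mathcal P^r}o_xo_y+C_r\Big(|\delta_y|^ro_x+|\delta_x|^ro_y+\Big(\sum_{i\ne x,y}|E_{ix}E_{iy}|^{r/2}\Big)^2+k^{2-r}\Big).
\]
By \eqref{eq:most} the first term has mean at most $(6\theta^{r-2}+o(1))S'_r/k$. The next two have mean $o(S_r'/k)$. The square has mean $O(S'_r/k^2)$, since the matrix $(|E_{ij}|^{r/2}\mathbf 1_{i\ne j})$ has bounded norm and squared Hilbert--Schmidt norm $S_r'$. This proves \eqref{eq:A}. In the same way $\E_k\sum_i|\dot\delta_i|^r\le(3\theta^{2r-2}+o(1))S_r/k+C(S_r'/k^2+k^{2-r})$, which proves \eqref{eq:B}.

For \eqref{eq:C} let $\psi(a)=(|a|-\theta_0)_+^r$, and fix a small $\eps$ independent of $r$. At most $CS_r'$ pairs $i\neq j$ have $|E_{ij}|\ge\eps$. By \eqref{eq:mv}, each of them increases the mean by at most $\psi(E_{ij})/(10k)+C\cN/k^2$. The remaining pairs contribute at most $C\sum|\dot E_{ij}|^2\le C$ in total.

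Call $(x,y)$ clean if $|\delta_x|,|\delta_y|,|E_{xy}|\le\eps$, no $i$ has both $|E_{ix}|>\eps$ and $|E_{iy}|>\eps$, and one of $x,y$ meets no off-diagonal entry exceeding $\theta$. A pair is not clean with probability at most
\[
C(S_r/k+S_r'/k^2+\mathfrak n^2/k^2),\qquad\text{where }\mathfrak n^2/k^2=o(S_r''/k).
\]
For a clean pair, with $y$ meeting no large entry, and for $|E_{ij}|<\eps$,
\[
|E^+_{ij}|\le\max(|E_{ix}E_{yj}|,|E_{iy}E_{xj}|)+C\eps .
\]
If the first product is the larger, then $\psi(E_{ij}^+)\le\theta^r\psi(E_{ix})$, and $\psi(E_{ij}^+)=0$ unless $|E_{yj}|\ge c$. The number of such $j$ is bounded independently of $r$. Clean pairs therefore contribute at most $C\theta^rS_r''/k$, with $C$ independent of $r$. This proves \eqref{eq:C}.

\smallskip\emph{Step 5: conclusion.} Initially $S'_r\le Cn$ and $\E(S_r+S_r'')\le C$, by Lemma~\ref{lem:init}. Solving \eqref{eq:A}--\eqref{eq:C} in turn gives the stated bound on $S'_r$, and
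\[
\E'S_r\le C\big((k/n)^{0.95}+k^{1-r/3}\big),\qquad\E'S_r''\le C\big(n^{0.01}(k/n)^{0.95}+k^{2-r/3}\big).
\]
An irregular pair has conditional probability at most $C(S_r''+k^{0.01}S_r)/k^2$. We have $\mathfrak n\le CS''_r$, and \eqref{eq:C} allows us to apply the maximal inequality for nonnegative supermartingales on each dyadic block of levels. Summing over the levels $\geq k$, these two causes of stopping have probability at most $C(n^{-0.94}+k^{2-r/3})$. This proves the bound on $\tau$.

Finally, a live level fails to be flat with probability at most $Ck^{r/100}(k^2n^{-0.95}+k^{1-r/3})$. Take for $r$ the smaller of $\lceil3\log n/\log k\rceil$ and a large constant depending on $b$.
\end{proof}

\subsection{Decorrelation}
Let $\cT(z,z')$ be the matrix $\cT$ of the states at $z$ and $z'$.

\begin{prop}\label{prop:dec}
Each of the following holds at level $k$ except with probability $C_b(k^{-b}+n^{-0.9})$.
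\begin{enumerate}
\item[(a)] If $|z-z'|\ge n^{-1/1000}$, then $\|\cT(z,z')\|\le Ck/(n|z-z'|^4)+Ck^{-1/4}$.
\item[(b)] If $k=n^\kappa$ with $\kappa\in(0,c_0]$ fixed and $n|z-z'|^2\ge k^3$, then $\|\cT(z,z')\|\le Ck^{-1/4}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cY=\|E-E'\|_2^2$, where $E'$ is either $E(z')$ or $E^L(z')$, and let $\cY_*$ be the smaller of the two values. By \eqref{eq:ward},
\[
\Re(1-\cT_{\rm rc})=\tfrac12|\cT_{\rm rr}+\cT_{\rm cc}|+(\cY_*+O(\cN))/4k ,
\]
where $\cN$ now stands for the sum of its two values. If $\cY_*\gg\cN$, it follows that $\det(1-\sX\cT)=|1-\cT_{\rm rc}|^2-\cT_{\rm rr}\cT_{\rm cc}\ge c(\cY_*/k)^2$. Then $\mathcal M=\cT(1-\sX\cT)^{-1}$ has norm at most $C(k/\cY_*)^2$.

By \eqref{eq:ricc}, while $\|\mathcal M\|\le k^{1/100}$ we have $\E_k\dot{\mathcal M}=-\mathcal M/k+O(k^{-1.3})$ and $\|\dot{\mathcal M}\|\le Ck^{-0.98}$. Suppose that $\|\mathcal M\|\le k_1^{1/200}$ at some level $k_1$. Azuma's inequality gives $\|\mathcal M_j\|\le(j/k_1)\|\mathcal M_{k_1}\|+j^{-1/4}$ at all live levels $j\in[k,k_1]$, except with probability $O(k^{-b})$. Also $\|\cT\|\le C\|\mathcal M\|$. Lemma~\ref{lem:init}(c) gives $\cY_*\ge cn|z-z'|^2$ initially, so taking $k_1=n$ proves (a).

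For (b) it suffices to show that $\cY\ge k_1/3$ at level $k_1=k^2$, for both choices of $E'$. Work at a level $j>k_1$. Put $Y=E-E'$, $H=(E+E')/2$, and
\[
\mathsf y=\|Y\sB\|_2^2+\|YE\sB\|_2^2+\|YE'\sB\|_2^2,\qquad\text{so that}\quad\mathsf y\le C,\quad\E_j\mathsf y\le C\cY/j .
\]
Let $Y_x,Y_y$ and $H_x,H_y$ be the columns of $Y\sB$ and $H\sB$, and let $\Theta=Y_xH_y^*+H_xY_y^*$. Expanding \eqref{eq:step}, with $\mathsf e$ the sum of its two values,
\[
\dot\cY=-2\|Y\sB\|_2^2+\|\Theta+\Theta^*\|_2^2+2\tr\big(\sX\sB^*(EYE-E'YE')\sB\big)+O(\mathsf e\sqrt{\mathsf y}+\mathsf e^2).
\]
The trace has mean zero, $\E_j|\tr\Theta^2|\le C/j$, and
\[
\|\Theta\|_2^2=|Y_x|^2|H_y|^2+|H_x|^2|Y_y|^2+2\Re\big[(Y_x^*H_x)(Y_y^*H_y)\big].
\]
By \eqref{eq:ward}, $\E_j|H_x|^2=1-\frac14\E_j|Y_x|^2+O(\cN/j)$, and likewise for $y$. The means of $Y_x^*H_x$ and $Y_y^*H_y$ have real parts $O(\cN/j)$. Their imaginary parts are opposite, because $\tr YH$ is real. The terms linear in $\cY$ therefore cancel, and
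\[
\E_j\dot\cY\ge-\cY^2/j^2-C(\sqrt{\cN\cY}+\cN)/j,\qquad\E_j\dot\cY^2\le C(\cY+\cN)/j,\qquad|\dot\cY|\le C .
\]
We may stop when $\cN>k_1^{1/2}$, at a negligible cost in probability. While $\cY\ge k_1/10$, the process $1/\cY$ has total drift at most $(1+o(1))/k_1$, increments $O(k_1^{-2})$, and total conditional variance $O(k_1^{-3}\log n)$. It starts from $O(k^{-3})$. Freedman's inequality shows that it stays below $3/k_1$, with the required probability.
\end{proof}

\section{Almost null vectors are Gaussian}\label{sec:waves}

Fix the states at level $k$ at one or two points $z,z'$, and let $\pi$ be the uniform bijection that remains. Each point gives two \emph{types}: the right type $(\sD,E)$ and the left type $(1-\sD,E^L)$. Types are indexed by $\mathsf t$. A zero-sum vector $g$ on the $k$ edges of $\pi$ is an \emph{$L$-wave} of type $\mathsf t$ if $\|g\|_\infty\le L$ and $\|(1-Q^{\mathsf t})\iota^{\mathsf t}g\|\le L$.

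\begin{prop}\label{prop:waves}
There is $\beta\in(0,1)$ with the following property, for large $k$. Suppose that the states are admissible and flat, and that $\|\cT\|\le k^{-1/5}$ for the pairs $(z,\bar z)$, $(z',\bar z')$, $(z,z')$, $(z,\bar z')$. Then, with probability at least $1-e^{-\sqrt k}$, for every choice of one $k^\beta$-wave $g^{\mathsf t}$ of each type, the empirical law of $(g_j^{\mathsf t})_{\mathsf t}$ over the edges $j$ is within Wasserstein distance $W_2\le k^{-\beta}$ of a product of centered circular Gaussian laws.
\end{prop}

\begin{proof}
Put $L=k^\beta$, $\eps=k^{-1/1000}$ and $\delta=k^{-1/100}$. We add to each $V^{\mathsf t}$ one vector that is constant on each side, so as to work in $\C^{2k}$; this changes entries by $O(1/k)$. Suppose that the bad permutations have probability at least $e^{-\sqrt k}$. Let $\pi$ be uniform among them, and choose bad waves $g=g(\pi)$.

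\smallskip\emph{Step 1: a cloud of almost null vectors.} Fix a type and let $\mathsf G$ be as in \eqref{eq:angles}. Let $\mathsf U$ be a Haar unitary and $\nu^2=(1-\sqrt\eps)\sqrt\eps/s^2$. The lower bound following \eqref{eq:second}, with $t=\sqrt\eps$, gives
\[
\det(\eps+\mathsf G)\le\frac{Cs^{2k}}{(1-\sqrt\eps)^k\det M}\,\E_{\mathsf U}|\det(T+\nu\tilde M^{1/2}\mathsf U+\pi)|^2 .
\]
Average over all $\pi$ by \eqref{eq:second}, and apply \eqref{eq:concave} with $\eta=C\nu$. Jensen's inequality then gives $\E\log\det(\eps+\mathsf G)\le k\log s^2+Ck\eps^{1/4}$, also for our conditioned $\pi$.

Given $\pi$, let $v^{\mathsf t}-g^{\mathsf t}$ be independent circular Gaussian vectors with covariances $\eps^2(\eps+\mathsf G^{\mathsf t})^{-1}\le\eps$. We condition them to have all entries of modulus at most $1$, which has a negligible effect. Let $h$ denote differential entropy and put $h_0=k\sum_{\mathsf t}\log(\boldsymbol\pi e\eps^2/s_{\mathsf t}^2)$, where $\boldsymbol\pi=3.14\ldots$. Then
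\begin{equation}\label{eq:cloud}
h(v\mid\pi)\ge h_0-Ck\eps^{1/4},\qquad\E\|(1-Q^{\mathsf t})\iota^{\mathsf t}v^{\mathsf t}\|^2\le k\eps^2(1+\eps).
\end{equation}

\smallskip\emph{Step 2: counting.} Partition the space of values of $v_j$, of real dimension at most $8$, into cubes of side $\eps^3$. At most $k^{1/10}$ cubes can occur. Label both ends of the edge $j$ by the cube containing $v_j$, and let $\mathsf H=(n_a)$ be the histogram of the labels. At each of the $2k$ ends $i$, draw $\Xi_i$ independently and uniformly from its cube. Given $\mathsf H$, the value at a uniform row and the value at a uniform column have the same law $\mu$.

The labels confine $\pi$ to $\prod_an_a!$ permutations, and $\mathsf H$ has entropy at most $k^{1/5}$. Given $\mathsf H$, the mutual information between $\pi$ and the labels is therefore at least $k$ times the mean Shannon entropy of $\mathsf H/k$, minus $k^{0.6}$. The entropy of the labels given $(\pi,\mathsf H)$ is at least $h(v\mid\pi)-k\log(\text{volume of a cube})-k^{1/5}$. Adding the two,
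\begin{equation}\label{eq:count}
h(\Xi\mid\mathsf H)-k\,\E h(\mu)\ge h_0-Ck\eps^{1/4}.
\end{equation}

\smallskip\emph{Step 3: heat flow.} We follow the entropic proof of the Brascamp--Lieb inequality \cite{CC}. Mixing $Q^{\mathsf t}$ with a diagonal matrix, with weight $C\delta$, gives a matrix $0<\tilde Q<1$ whose diagonal is exactly $\sD$. Let $G^{\mathsf t}$ be independent circular Gaussian vectors with covariance $\mathcal C^{\mathsf t}=\sD^{-1/2}\tilde Q\sD^{-1/2}$, which has unit diagonal. Set $\Xi(t)=\Xi+\sqrt t\,G$, and let $\mu_t$ be the corresponding Gaussian convolution of $\mu$.

At time $t=\eps^{-2}$, split $\sD^{1/2}\Xi^{\mathsf t}(t)$ along $V^{\mathsf t}$ and its complement. By \eqref{eq:cloud} the two parts have mean squared norms at most $kt(1+C\eps)$ and $k\eps^2(1+C\eps)$. The Gaussian upper bound on their entropies, and $h(\mu_t)\geq\sum_{\mathsf t}\log(\boldsymbol\pi et)$, give
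\[
h(\Xi(t)\mid\mathsf H)-k\,\E h(\mu_t)\le h_0+Ck\eps\qquad(t=\eps^{-2}).
\]
Now fix $\mathsf H$. Let $\rho^{\mathsf t}=-\bar\partial_{\mathsf t}\log\mu_t$ and $\boldsymbol\rho^{\mathsf t}=(\rho^{\mathsf t}(\Xi_i(t)))_i$. By de Bruijn's identity, $\frac d{dt}h(\Xi(t))=\sum_{\mathsf t}\E\langle\varrho,\mathcal C\varrho\rangle$, where $\varrho$ is the corresponding score of $\Xi(t)$. We bound this below by using $\langle\varrho-\sD\boldsymbol\rho,\mathcal C(\varrho-\sD\boldsymbol\rho)\rangle\ge0$. Integration by parts and $p+q=1$ give $\E\langle\varrho,\mathcal C\sD\boldsymbol\rho\rangle=\E\langle\boldsymbol\rho,\sD\boldsymbol\rho\rangle=k\int|\rho|^2d\mu_t$. Hence
\[
\frac d{dt}\big[h(\Xi(t))-kh(\mu_t)\big]\ge k\mathcal I(t):=\sum_{\mathsf t}\E\langle\boldsymbol\rho^{\mathsf t},\mathcal A^{\mathsf t}\boldsymbol\rho^{\mathsf t}\rangle\ge0,\qquad\mathcal A=\sD^{1/2}(1-\tilde Q)\sD^{1/2}.
\]
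By \eqref{eq:count} and Markov's inequality, we can fix $\mathsf H$ so that $\int_0^{\eps^{-2}}\mathcal I\le C\eps^{1/4}$ and $\mu$ is within $W_2$-distance $C\sqrt\eps$ of the empirical law of some bad $g(\pi)$. In particular the mean of $\mu$ is $O(\sqrt\eps)$. We reach a contradiction by showing that $\mu$ is nearly a product Gaussian.

\smallskip\emph{Step 4: chaos of order at least two.} Given $\Xi$, expand $\rho^{\mathsf t}(\Xi_i+\sqrt t\,G_i)$ in complex Hermite polynomials of $G_i$. The form $k\mathcal I$ splits into one term for each Hermite polynomial. The matrix of this term is the entrywise product of $\mathcal A^{\mathsf t}$ with the corresponding factors $\mathcal C^{\mathsf t'}$ and $\overline{\mathcal C^{\mathsf t'}}$, so it is nonnegative. In degree at least two, its diagonal is $s_{\mathsf t}^2$ and its off-diagonal row sums are $O(\delta)$, by flatness. So the mean squared norms $u_m$ of the chaoses of order $m$ satisfy $\sum_{m\ge2}u_m\le C\mathcal I(t)$.

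The derivatives of $\rho$ are given by cumulants of the posterior law of $\Xi_i$, so they are bounded polynomially in $L,t,1/t$. H\"older's inequality $\sum_{m\geq2}m^2u_m\le(\sum_{m\ge2}u_m)^{1/3}(\sum m^3u_m)^{2/3}$ then gives
\begin{equation}\label{eq:hess}
\int|\nabla^2\rho|^2d\mu_t\le(L+t+1/t)^C\,\mathcal I(t)^{1/3}.
\end{equation}
We now use stochastic localization \cite{El}. As functions of the precision $\varsigma=2/t$, the posterior mean $\mathsf m$, real covariance $\mathsf A$ and third cumulant $\mathsf k$ of a sample from $\mu$ satisfy
\[
d\mathsf m=\mathsf A\,dW,\qquad d\mathsf A=-\mathsf A^2d\varsigma+\mathsf k\,dW .
\]
As functions of the observation $y$ they satisfy $\mathsf m=y-t\rho$, $\nabla\mathsf m=\varsigma\mathsf A$ and $\nabla^2\mathsf m=\varsigma^2\mathsf k$. Let $\bar{\mathsf A}=\mathsf A_0(1+\varsigma\mathsf A_0)^{-1}$ be the noiseless solution. The drift is contractive on nonnegative matrices, so $\E\|\mathsf A-\bar{\mathsf A}\|_2^2\le\int_0^\varsigma\E|\mathsf k|^2$.

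Let $\eta$ be a sufficiently small power of $\eps$, and choose $\beta$ so that $L\le\eta^{-1/1000}$. Using $|\mathsf k|\le CL^3$ for $\varsigma\le\eta^3$ and \eqref{eq:hess} afterwards, we find $\E\|\mathsf A-\bar{\mathsf A}\|_2^2\le\eta^{2.9}$ for all $\varsigma\le1/\eta$. At precision $1/\eta$ the sample is within $C\sqrt\eta$ of $\mathsf m$ in $L^2$. Comparing $\int\mathsf A\,dW$ with $\int\bar{\mathsf A}\,dW$ shows that $\mu$ is within $C\sqrt\eta$ of the centered Gaussian law with covariance $\mathsf A_0$.

\smallskip\emph{Step 5: the first chaos.} Choose $t\in[C'L^2,2C'L^2]$, with $C'$ large, such that $\mathcal I(t)\le C\eps^{1/4}$. By Step 4, the first chaos coefficients are constant in $i$, up to a mean square error $\eta^2$. A constant coefficient of $G^{\mathsf t'}$ in $\rho^{\mathsf t}$ is weighted in $k\mathcal I$ by $\tr(\mathcal A^{\mathsf t}\mathcal C^{\mathsf t'})$, and one of $\overline{G^{\mathsf t'}}$ by $\tr(\mathcal A^{\mathsf t}\overline{\mathcal C^{\mathsf t'}})$.

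By the hypothesis on $\cT$, the second weight is always $(2s^2+o(1))k$, and so is the first for types at different points. For the two types at the same point, the diagonal blocks of $E$ and $E^L$ are opposite, so the first weight is at least $s^2k(2-2\cT_{\rm rc}(z,z)-o(1))\ge ck$. Thus all coefficients are $O(\eta)$, except that of $G^{\mathsf t}$ in $\rho^{\mathsf t}$. It follows that $\bar{\mathsf A}$, and hence $\mathsf A_0$, is within $\sqrt\eta$ of a matrix that is scalar on each complex coordinate. This contradicts the choice of $g$.
\end{proof}

\section{The last steps of the elimination}

\subsection{Gaussian models for the resolvent}
Let $S$ be a uniform set of $k\le n^{c_0}$ edges of $P^{(d)}$, and let $I\subset S$ be a uniform subset of size $K=k^\eps$, where $\eps\le\beta/1000$. Fix a \emph{frame}, that is, real orthonormal zero-sum vectors $u_1,\dots,u_m\in\mathbb R^{\mathsf M}$. A sample $J$ of $\mathsf M$ independent uniform points of $S$ places these vectors in $\cH_S$. We define
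\[
W_J(z)=\frac1s\big(\langle u_a,\cG u_b\rangle-p\mathbf 1_{a=b}\big)_{a,b\le m}.
\]
Samples with a repetition or meeting $I$ have probability $O(K/k)$, and are counted as exceptional.

We call $z$ \emph{good} if the conclusion of Proposition~\ref{prop:waves} holds on $S$, and the states at $z$ of the following sets of open edges are flat: every $I\cup\{j\}$ with $j\in S\setminus I$; all but a fraction $1/k$ of the sets $I\cup J$; and half of the sets $I'$ of size $K^{200}$ with $I\subset I'\subset S$. A pair of good points is good if the conclusion of Proposition~\ref{prop:waves} holds for the pair. When Proposition~\ref{prop:dec} applies to the relevant pairs, goodness fails with probability at most
\begin{equation}\label{eq:good}
C_{b,\eps}\,k\,(k^{-b}+n^{-0.9})\qquad\text{for every }b .
\end{equation}

\begin{lemma}\label{lem:rep}
Let $z$ be good.
\begin{enumerate}
\item[(a)] Vectors of norm $\sqrt k$ in $\cG_S\cH_I$ are right $CK^{100}$-waves, and $\|\cG_Sr\|\ge c\sqrt k\,K^{-100}\|r\|$ for $r\in\cH_I$. The same holds for $\cG_S^*$ and left waves.
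\item[(b)] There is an operator $\mathsf L=\sum_{\alpha<K}\sigma_\alpha g_\alpha\tilde g_\alpha^*$ such that $W_J=(\langle u_a,\mathsf Lu_b\rangle)+O(K^{-1/100})$ whenever $I\cup J$ is flat. Here $\sigma_1\geq\sigma_2\geq\dots\ge0$, and $(g_\alpha)$, $(\tilde g_\alpha)$ are orthogonal families of vectors of norm $\sqrt k$ in $\cG_S\cH_I$ and $\cG_S^*\cH_I$. Moreover $k\sigma_1\ge\|\cG_I\|-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $I\cup J$ is flat, and let $\mathcal J=\cH_{I\cup J}\ominus\cH_I$. This space has an orthonormal basis with bounded $\ell^1$ norms, so the compression $Q_{\mathcal J}$ of $Q$ to $\mathcal J\oplus\mathcal J$ is $\sD+O(K^{-1/100})$. Among the vectors \eqref{eq:VS} with a prescribed $\mathcal J$-part, the least squared norm of the $I$-part is the quadratic form of $Q_{\mathcal J}^{-1}-1$, namely
\begin{equation}\label{eq:minnorm}
\big(1+O(K^{-1/100})\big)\big(p\|\xi_{\mathcal J}\|^2+q\|\zeta_{\mathcal J}\|^2\big).
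\end{equation}
If only $r_{\mathcal J}=\zeta_{\mathcal J}-\xi_{\mathcal J}$ is prescribed, the minimizer thus has $\zeta_{\mathcal J}=(p+O(K^{-1/100}))r_{\mathcal J}$. On the other hand, with $Y=\cG_I-q$ and $P_I$ the projection on $\cH_I$, the squared norm of the $I$-part is $\|Yr_I+P_I\cG r_{\mathcal J}\|^2+s^2\|r_I\|^2$. Minimizing over $r_I$ proves (b), with the singular value decomposition of
\[
s\,\mathsf L=\cG_SP_I(Y^*Y+s^2)^{-1}Y^*P_I\cG_S .
\]
The compression of $s\,\mathsf L$ to $\cH_I$ is $Y+O(1)$, which gives the bound on $\sigma_1$.

For (a) let $g=\cG_Sr$ with $r\in\cH_I$, and put $\mathsf n^2=\|Yr\|^2+s^2\|r\|^2$. By \eqref{eq:minnorm} with $J=\{j\}$, every $g_j$ is within $C\mathsf n$ of the average of $g$ on $I$. As $g$ has zero sum, $\|g\|_\infty\le C\mathsf n$. If $I'$ is flat, the compression of its state to two copies of $\cH_{I'}\ominus\cH_{I'\setminus I}$ has norm $O(K\cdot K^{-2})$. A vector of $V$ then has a fixed fraction of its norm outside this space, so $\sum_{j\in I'\setminus I}|g_j|^2\ge c\,\mathsf n^2$. Averaging over $I'$ gives $K^{200}\|g\|^2/k\ge c\,\mathsf n^2$. Since $\|(1-Q)\iota g\|\le\|r\|\le C\mathsf n$, this proves (a).
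\end{proof}

We identify an $m\times m$ matrix with its graph in the compact Grassmannian $\Gr_m$ of $m$-planes in $\C^{2m}$. The uniform law on $\Gr_m$ is the spherical ensemble; it is preserved by inversion and by taking corners. The \emph{Gaussian model} $\nu_\sigma$ is the law of $\sum_\alpha\sigma_\alpha\mathbf g_\alpha\tilde{\mathbf g}_\alpha^*$, where $\mathbf g_\alpha,\tilde{\mathbf g}_\alpha$ are independent standard Gaussian vectors in $\C^m$. It is invariant under $\mathbb U=U(m)\times U(m)$.

\begin{lemma}\label{lem:lln}
Fix a frame and $\eta>0$. If $\eps$ is small enough and $k$ is large, the following hold given $(A,S,I)$.
\begin{enumerate}
\item[(a)] For a good pair, the law of $(W_J(z),W_J(z'))$ over $J$ is within $\eta$ of $\nu_{\sigma(z)}\otimes\nu_{\sigma(z')}$.
\item[(b)] Let $z$ be uniform on a square in which all but a fraction $2/k$ of the points, and of the pairs, are good. Then, for all but a fraction $k^{-\beta/3}$ of the samples $J$, the law of $W_J(z)$ \emph{over $z$} is within $\eta$ of the average of $\nu_{\sigma(z)}$ over good $z$.
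\end{enumerate}
\end{lemma}

The exponent $\beta/3$ does not depend on the frame or on $\eta$. This is essential in Section~\ref{sec:wells}.

\begin{proof}
Since $\sigma$ is arbitrary, we first compactify. Let $\varsigma^2=\sum_{\alpha>m}\sigma_\alpha^2$ and $\hat\sigma=(\sigma_\alpha/\varsigma)_{\alpha>m}$, with $\hat\sigma=(1,0,\dots)$ if $\varsigma=0$. Let $\mathbf y$ consist of the frame coordinates of $g_\alpha,\tilde g_\alpha$ for $\alpha\le m$, and of $\sum_{\alpha>m}\hat\sigma_\alpha g_\alpha\tilde g_\alpha^*$.

The Pl\"ucker vector of $(\langle u_a,\mathsf Lu_b\rangle)$, that is, the list of its minors, is a polynomial in $\mathbf y$. Divide it by its $L^2$ norm under the Gaussian model, whose square is comparable to $\sum_{a\le m}e_a(\sigma^2)$. The coefficients are then bounded, because $\varsigma^2e_a\le(a+1)e_{a+1}$ for $a<m$. So the parameter $\vartheta$, formed by these coefficients and $\hat\sigma$, lies in a compact set for pointwise convergence. At a limit point, a loss of $\ell^2$ mass of $\hat\sigma$ is replaced by an independent Ginibre matrix. The Gaussian laws of $\mathbf y$ depend continuously on $\vartheta$ and have uniformly exponential tails. The Pl\"ucker polynomial has norm one, so it is almost surely nonzero, and the point of $\Gr_m$ is almost surely a continuous function of $(\vartheta,\mathbf y)$.

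By compactness and the method of moments, it suffices to match, up to a fixed tolerance, the averages of finitely many functions $\chi(\vartheta)\mathsf q(\mathbf y)$, with $\chi$ continuous and $\mathsf q$ a monomial. By Proposition~\ref{prop:waves}, Lemma~\ref{lem:rep}(a) and polarization, each mixed empirical moment of bounded order of the waves of a good pair is within $K^Ck^{-\beta}$ of its value for independent standard Gaussians. The same then holds for the joint moments of $(\mathbf y(z),\mathbf y(z'))$ over $J$. We choose $\eps$ so that $K^C\le k^{\beta/2}$, which proves (a).

For (b), the average over good $z$ of $\chi(\vartheta)\mathsf q(\mathbf y)$, centered at its Gaussian value, has second moment $O(k^{-\beta/2})$ over $J$. We apply Chebyshev's inequality. The fraction of points $z$ at which $I\cup J$ is not flat is controlled by Markov's inequality.
\end{proof}

\subsection{The spherical limit}\label{sec:sph}
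Suppose that the span of the frame contains $u=(e_a-e_b)/\sqrt2$. Switching the edges $a,b$ replaces $\pi$ by $\pi(1-2uu^*)$ and preserves the law of $A$. In \eqref{eq:VS} it replaces $\xi$ by $(1-2uu^*)\xi$. The graph of $W_J$ is the space of vectors $(\sqrt p\,\xi,\sqrt q\,\zeta)$, written in the orthonormal basis $(\sqrt p,\sqrt q)$, $(-\sqrt q,\sqrt p)$ of $\C^2$. The switching therefore acts on $\Gr_m$ as the unitary reflection $\mathfrak r$ along the vector $(\sqrt p\,u,-\sqrt q\,u)$.

As $0<p<\frac12$, this reflection does not normalize $\mathbb U$. The Lie algebra of $\mathbb U$ is maximal in $\mathfrak u(2m)$, because the off-diagonal blocks form an irreducible module. Hence
\begin{equation}\label{eq:gen}
\mathbb U\text{ and }\mathfrak r\,\mathbb U\,\mathfrak r\text{ generate }U(2m).
\end{equation}

\begin{prop}\label{prop:sph}
Fix nonreal $z,z'$ with $z'\ne z,\bar z$, and fix $K_0\ge2$. Then $F_{K_0}(z)$ and $F_{K_0}(z')$ converge in law to independent variables. Their means tend to $\frac12$ as $K_0\to\infty$, uniformly in $z,z'$.
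\end{prop}

\begin{proof}
Take for the frame a basis of the zero-sum vectors in $\mathbb R^{K_0}$, so that $m=K_0-1$. By Lemma~\ref{lem:lln}(a), any limit law of $(W_J(z),W_J(z'))$ is invariant under $\mathbb U\times\mathbb U$. It is also invariant under the pair of reflections. By \eqref{eq:gen} it is the product of two uniform laws.

In the limit we may therefore take $\xi=G_1/\sqrt p$ and $\zeta=G_2/\sqrt q$, with $G_1,G_2$ independent Ginibre matrices. Then
\[
F_{K_0}=\log|\det(\zeta-\xi)|^2-\log\det(q\xi^*\xi+p\zeta^*\zeta).
\]
The eigenvalues $x_i$ of $(G_1^*G_1+G_2^*G_2)^{-1}G_1^*G_1$ have density proportional to $\prod_{i<j}(x_i-x_j)^2$ on $[0,1]^m$, and
\[
\E F_{K_0}=-2m\log s+\E\sum\log x_i-\E\sum\log\big(\gamma^{-2}x_i+\gamma^2(1-x_i)\big).
\]
The first expectation is $-2m\sum_{j=m+1}^{2m}1/j=-2m\log2+\frac12+o(1)$. For the second, integration by parts gives $\E(\sum_i(t-x_i)^{-1})^2=m^2/(t(t-1))$ for real $t\notin[0,1]$. The variance of this sum is bounded, by the Christoffel--Darboux formula. Integrating in $t$, the second expectation is $2m\log\frac{\gamma+\gamma^{-1}}2+o(1)=-2m\log(2s)+o(1)$.
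\end{proof}

\subsection{A small-ball estimate}
\begin{prop}\label{prop:ball}
There is $c_1\in(0,10^{-3})$ such that, for $|\Im z|\ge n^{-1/1000}$, $k\le n^{c_1}$ and $t\ge1$,
\[
\P(|F_k|\ge tk^2)\le Ce^{-ct}+Cn^{-c_1}.
\]
\end{prop}

\begin{proof}
Switching two uniform edges $a,b$ multiplies $\det(A-z)$ by $f_{ab}=1-\langle e_a-e_b,\cG(e_a-e_b)\rangle$. Let $\alpha=\P(|f_{ab}|\le j^{-\beta})$, where $j\le n^{c_0}$. By Cauchy--Schwarz, the four numbers $f_{ab},f_{a'b},f_{ab'},f_{a'b'}$ are all this small with probability at least $\alpha^4$. With $r=e_b-e_{b'}$, their alternating sum is
\[
(\cG r)_a-(\cG r)_{a'}+\overline{(\cG^*r)_a-(\cG^*r)_{a'}} .
\]
Take $|S|=j$, $\eps=\beta/1000$, $b,b'\in I$ and $a,a'\in S$. If $z$ is good, Lemma~\ref{lem:rep}(a) and Proposition~\ref{prop:waves} show that this sum is close to a circular Gaussian, with standard deviation at least $cj^{-\beta/10}$ and relative $W_2$ error $O(j^{-\beta})$. With \eqref{eq:good}, we obtain $\alpha^4\le Cj^{-\beta}$. The law of $\log|f_{ab}|$ is symmetric, so choosing $j$ suitably gives
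\[
\P(|\log|f_{ab}||\ge t)\le Ce^{-ct}+Cn^{-c}.
\]
For a set $S'$ of three edges, \eqref{eq:second} and \eqref{eq:VS} bound $\|\cG_{S'}\|$ by a constant times the largest factor by which a permutation of $S'$ multiplies $|\det(A-z)|$. Each such factor is a product of at most two factors distributed as $|f_{ab}|$. If $|S|=k$, then $\|\cG_S\|\le Ck\max\|\cG_{S'}\|$, the maximum being over the triples that contain a fixed point of $S$. Finally $|F_k|\le Ck\log(2+\|\cG_S\|)$ by \eqref{eq:VS}, and a union bound finishes the proof.
\end{proof}

\subsection{Deep wells are rare}\label{sec:wells}
The exponent $c_1$ above is too small to control an integral of $\Psi_n$. The next result supplies an exponent larger than $\frac12$.

\begin{prop}\label{prop:wells}
Let $\ell=n^\kappa$, with $\kappa>0$ fixed and sufficiently small. For every square $\square$ of side $\sqrt{\ell/n}$,
\[
\P\big(\sup\nolimits_\square2\Psi_n<-\ell\big)\le Cn^{-0.8}.
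\]
\end{prop}

We use frames of vectors $(e_a-e_b)/\sqrt2$ on disjoint pairs. Take $j+m$ pairs, switch the first $j$, and keep the last $m$. By the Woodbury formula, this maps $W$ to
\[
\mathcal S_j(W)=W_{22}-W_{21}(W_{11}-\mathsf c)^{-1}W_{12},\qquad\mathsf c=(1-2p)/2s\neq0 .
\]
On the Grassmannian, $\mathcal S_j$ is an intersection followed by a projection. It is continuous, jointly with $\mathsf c$, at every plane transverse to the graph of $\mathsf c\cdot\mathrm{Id}$. By the cosine-sine decomposition, almost every point of every $\mathbb U$-orbit is transverse. The following lemma says that an infinite singular value is not forgotten after finitely many switchings.

\begin{lemma}\label{lem:pers}
Let $j\geq1$ and $m\ge3j+2$. Suppose that laws on $\Gr_{j+m}$ converge to a limit of mixtures of Gaussian models, in which a mass at least $\frac12$ has $\sigma_1\to\infty$. Then their images under $\mathcal S_j$ do not converge to the uniform law.
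\end{lemma}

\begin{proof}
The limit is a mixture of limits of Gaussian models, and $\mathcal S_j$ is almost surely continuous for each of them. Consider a component obtained with $\sigma_1\to\infty$, and put $W'=\mathcal S_j(W)$. We show that either $W'$ lies in a fixed null set, or the inverse of one of its corners has infinite lower density at $0$. By Fatou's lemma, a mixture that charges such components cannot be the spherical ensemble, whose density is bounded.

If $\sum_{\alpha>j}\sigma_\alpha^2\to\infty$, then $e_{j+1}(\sigma^2)/e_j(\sigma^2)\to\infty$, so $j+1$ singular values of $W_{22}$ diverge in probability. As $W'-W_{22}$ has rank at most $j$, the limit of $W'$ is not a finite matrix.

Otherwise, along a subsequence, exactly $r\in[1,j]$ of the $\sigma_\alpha$ diverge. The other terms converge to a matrix $W_0$, which is a Gaussian series plus a multiple of a Ginibre matrix. If there is no Ginibre part and there are fewer than $2j$ nonzero terms, then $W'$ lies in the closure of the singular matrices.

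In the remaining case we pass to the corner of size $m'=j-r+1$. Given suitable auxiliary variables, $W_0$ is then a nondegenerate Gaussian matrix of size $j+m'$. Let $P$ project on the first $j$ coordinates. The inverse of $W'$ is the lower right block of $(W-\mathsf cP)^{-1}$, and the latter converges to
\[
\mathsf U\mathsf C\mathsf V^*,\qquad\mathsf C=\big(\mathsf V^*(W_0-\mathsf cP)\mathsf U\big)^{-1}.
\]
Here the columns of $\mathsf U$ and $\mathsf V$ span the orthogonal complements of $\tilde{\mathbf g}_1,\dots,\tilde{\mathbf g}_r$ and $\mathbf g_1,\dots,\mathbf g_r$. We may take $\mathsf U,\mathsf V$ to be independent Gaussian matrices of size $(j+m')\times(2m'-1)$. Then $(\mathsf U,\mathsf C,\mathsf V)$ has a positive continuous density on the set where all three have full rank.

Let $\mathsf U_2,\mathsf V_2$ be the last $m'$ rows, so that $W'^{-1}=\mathsf U_2\mathsf C\mathsf V_2^*$. Integrate first over $\mathsf V$. For $(\mathsf U,\mathsf C)$ in a compact set of full rank, the lower density at $0$ is at least $c\det(\mathsf U_2\mathsf U_2^*)^{-m'}$. The constant is positive because each fibre $\{\mathsf U_2\mathsf C\mathsf V_2^*=0\}$ contains matrices $\mathsf V$ of full rank, as $j\ge m'$. It is uniform because these fibres lie in a compact family. For the same reason, we can center the compact set at a full rank $\mathsf U$ for which $\mathsf U_2$ has corank one. That locus has complex codimension $m'$, so the integral of $\det(\mathsf U_2\mathsf U_2^*)^{-m'}$ diverges logarithmically.
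\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wells}]
Put $k=\ell^{1/10}$. Fix $j_0$ such that $k^{-\beta j_0/3}\le1/n$, and let $m=3j_0+2$. Choose $\eta$ small, depending on $j_0$, and then choose $\eps$ as in Lemma~\ref{lem:lln}, for all frames of at most $j_0+m$ pairs.

Call $A$ \emph{nice}, relative to $S$ and $I$, if $\square$ satisfies the hypothesis of Lemma~\ref{lem:lln}(b). Proposition~\ref{prop:dec}(b) applies to all but a fraction $O((k^3/\ell)^{1/2})\le1/k$ of the points and pairs. By \eqref{eq:good} and Markov's inequality, $A$ is nice except with probability $O(n^{-0.8})$. Call a sample \emph{typical for $A$} if the conclusion of Lemma~\ref{lem:lln}(b) holds for it.

At live levels $l$, the increments $\Delta_l$ of regular pairs are bounded, with conditional mean and variance $O(1/l)$. By Freedman's inequality, Lemma~\ref{lem:init}(b) and \eqref{eq:decomp}, we have $|2\Psi_n-F_K|\le\ell/2$ at a given $z$, except with probability $O(n^{-0.9})$. Outside an event of probability $O(n^{-0.8})$, a well therefore forces $F_K\le-\ell/2$ for at least half of the good points. By \eqref{eq:VS} and Lemma~\ref{lem:rep}(b), $\sigma_1\ge n$ at these points.

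Starting from $A_0=A$, switch independent uniform pairs $u_1,\dots,u_{j_0}$ of $S$, obtaining $A_1,\dots,A_{j_0}$. Draw also independent samples $J_1,\dots,J_{j_0}$ of $m$ pairs each. All $A_j$ are nice except with probability $O(n^{-0.8})$. Consider the event that $A_0$ has a well as above, all $A_j$ are nice, and for every $j$,
\[
(u_1,\dots,u_j,J_j)\text{ is typical for }A_0,\qquad(u_j,J_j)\text{ is typical for }A_{j-1}.
\]
Its probability is at least half the probability of a well, minus $O(n^{-0.8})$.

On this event, $(u_j,J_j)$ is not typical for $A_j$, for any $j$. Otherwise, the law over $z$ of the corresponding matrix $W$, and its image under $\mathfrak r$, would both be close to $\mathbb U$-invariant laws; note that $p$ varies by $o(1)$ on $\square$. By \eqref{eq:gen} and compactness, both laws would be close to uniform, and so would the law of $W_{J_j}$ for $A_j$. But this last matrix is $\mathcal S_j$ applied to the matrix of $(u_1,\dots,u_j,J_j)$ for $A_0$. For small $\eta$ and large $n$, this contradicts Lemma~\ref{lem:pers}.

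Now read the path backwards. Given $A_{j_0}$, the samples $(u_j,J_j)$ are still independent and uniform, and $A_j$ is determined by $A_{j_0}$ and the later samples. If $A_j$ is nice, its sample is atypical with conditional probability at most $k^{-\beta/3}$. The event thus has probability at most $k^{-\beta j_0/3}\le1/n$.
\end{proof}

\begin{lemma}\label{lem:ui}
Fix $c_2>0$. If $\mathcal X_n$ are arbitrary random subsets of a compact subset of $\Omega$, with expected area $O(n^{-c_2})$, then $\int_{\mathcal X_n}|\Psi_n|\to0$ in probability.
\end{lemma}

\begin{proof}
Take $\ell=n^\kappa$ with $\kappa<c_2/4$ small, and work on a slightly larger compact set. By Lemma~\ref{lem:init}(b) and a net argument, $|\log Z-2(n-1)U|+|\Sigma|\le\sqrt\ell$ at level $n$ for all $z$, with high probability. Then \eqref{eq:second} and \eqref{eq:concave} give $\int e^{2\Psi_n}\le e^{\ell/2}$ with high probability. The sub-mean inequality on disks of radius $1/n$ yields $2\Psi_n\le\ell$ everywhere.

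Consequently, $v=2\Psi_n-\ell+Cn(|z-z_0|^2-9\rho^2)$ is subharmonic and nonpositive on the disk $D(z_0,3\rho)$. By the Riesz representation and Harnack's inequality, its $L^3$ average on $D(z_0,\rho)$ is at most $C|\sup_{D(z_0,\rho)}v|$.

Tile the set by squares of side $\sqrt{\ell/n}$. On the union of the squares that are not wells, $\|\Psi_n\|_{L^3}\le C\ell$, so this part of $\mathcal X_n$ contributes $o(1)$. By Proposition~\ref{prop:wells}, the wells have total area at most $n^{-0.7}$ with high probability. Every disk of radius $n^{-0.3}$ then contains a square that is not a well, whence $\|\Psi_n\|_{L^3}\le Cn^{0.4}$ on the whole set. By H\"older's inequality the wells contribute at most $Cn^{0.4-0.7\cdot2/3}\to0$.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Proposition~\ref{prop:field}]
Let $\mathbb J$ be the $d\times d$ matrix of ones. The transfer matrix
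\[
\mathcal B=\begin{pmatrix}\alpha\mathbb J&\sqrt\beta(\mathbb J-1)\\ \sqrt\beta(\mathbb J-1)&\bar\alpha\mathbb J\end{pmatrix}
\]
satisfies $\det(1-\mathcal B)=\mathfrak D(\alpha,\beta)$. Whenever the series converges absolutely,
\begin{equation}\label{eq:transfer}
\sum_{w\in\mathcal W}\frac{t^{|w|}}{j_w}\,2\Re\big(\alpha^{i_+}\bar\alpha^{i_-}\beta^{i_0}\big)=-\log\det(1-t\mathcal B).
\end{equation}
The weights $a_w(z)\overline{a_w(z')}$ correspond to $\alpha=z\bar z'/d^2$ and $\beta=\gamma^2\gamma'^2$. For these values $\mathfrak D=(1-\beta)^{d-1}|z-z'|^2/d$. The matrix $\mathcal B$ is stochastic when $z=z'$, and always has spectral radius at most $1$. Hence $|\det(1-t\mathcal B)|\ge c|z-z'|^2$ for $0\leq t<1$. Integrating against $\phi\otimes\phi$ and letting $t\uparrow1$ shows that $\sum_w|\int\phi\,a_w|^2/j_w<\infty$, and gives the two logarithms in the covariance. The higher powers of $a_w$ contribute continuous functions, because $|a_w|\le\theta^{|w|}$ and $\sum_{|w|=l}|a_w|^2\le C$. The singularity of $\mathfrak m$ comes from its term $j=2$, which is the case $z'=\bar z$.
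\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a large $K$ and a small $\delta>0$. We use \eqref{eq:decomp} at level $\max(K,\tau(z))$. From now on $\Delta_k$ is set to zero for $k\le\tau(z)$.

\smallskip\emph{Step 1: the last levels.} Let $\mathcal X_n$ be the set of $z$ such that $|\Im z|<n^{-1/1000}$, or $\tau>n^{c_1/2}$, or $|F_k|\ge k^2\log^2n$ for some $k\le n^{c_1/2}$. Its expected area is $O(n^{-c_1/2})$. By Lemma~\ref{lem:ui} it contributes $o(1)$ to $\Psi_n(\phi)$. The terms of \eqref{eq:decomp} other than $F$ are $O(\log n)$ in $L^2$, so their integrals over $\mathcal X_n$ are negligible too.

Outside $\mathcal X_n$, Proposition~\ref{prop:ball} bounds the second moment of $F_k$ by $Ck^4$. By Cauchy--Schwarz and Proposition~\ref{prop:flat}, replacing $F_{\max(K,\tau)}$ by $F_K$ costs $O(1/K)+o(1)$ in $L^1$. The same bound makes $F_K$ uniformly integrable. By Proposition~\ref{prop:sph} and a variance computation after truncation, $\int_{\mathcal X_n^c}\phi F_K$ converges in probability to a constant. This constant tends to $\frac12\int\phi$ as $K\to\infty$.

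\smallskip\emph{Step 2: the levels $K<k\le\delta n$.} At a live level write $\Delta_k=-2\Re E_{xy}+\mathcal R_k$. The first term has conditional mean zero. Since $\E_k\delta_x\delta_y=-\Sigma^2/k^2$, expanding the logarithm gives
\[
\E_k\mathcal R_k=-\tfrac1k\Re\cT_{\rm rc}(z,\bar z)+O(\eta_k),\qquad\E_k\mathcal R_k^2\le C\eta_k,\qquad\eta_k=\E_k|E_{xy}|^3+\E_k\mathbf 1_{\rm irregular}+k^{-4/3}.
\]
Interpolating between $S_2'\le Ck$ and the bound on $S'_r$, Proposition~\ref{prop:flat} yields $\sum_{K<k\le\delta n}\E'\eta_k\le C(\delta^c+K^{-c})+o(1)$. The conditional covariance of the first terms at $z$ and $z'$ is $\frac2k\Re(\cT_{\rm rc}(z,z')+\cT_{\rm rc}(z,\bar z'))$. By Proposition~\ref{prop:dec}(a), for $|z-z'|\geq n^{-1/1000}$,
\[
\sum_{K<k\le\delta n}\frac{\E\|\cT(z,z')\|}k\le C\log\Big(1+\frac\delta{|z-z'|^4}\Big)+CK^{-1/4}+o(1).
\]
For closer points we use the trivial bound $C\log n$. The integral of $\phi\sum_{K<k\le\delta n}\Delta_k$ therefore tends to zero in $L^1$, as $n\to\infty$ and then $K\to\infty$, $\delta\to0$.

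\smallskip\emph{Step 3: the levels $k>\delta n$.} Fix $z$. For distinct open $i,j$, let $E^R_{ij}$ be the sum of $E(\mathsf p)$ over the paths from $i$ to $j$ in $\Gamma_k$ having fewer than $R$ edges of nonzero colour. We claim that
\begin{equation}\label{eq:local}
\lim_{R\to\infty}\limsup_{n\to\infty}\max_{k>\delta n}\frac1n\E'\|E-E^R\|_2^2=0 .
\end{equation}
First, $E_{ij}=E(\mathsf p)+o(1)$ for all but $o(n)$ of these paths, in expectation. We prove this by induction on the number of edges of colour $d$, starting from Lemma~\ref{lem:init}(a). When the last such edge $(x,y)$ of a path is revealed, it joins two shorter paths, say from $i$ to $x$ and from $y$ to $j$. Since $\|E\|_2^2=O(n)$ and $S_2=o(n)$, for all but a vanishing fraction of the choices, \eqref{eq:entry} reduces to $E^+_{ij}=E_{ix}E_{yj}+o(1)$. This is $E(\mathsf p)+o(1)$ by the definition of the weights. From then on, \eqref{eq:mv} shows that this entry changes by $o(1)$ with conditional probability $1-o(1)$.

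Next, put $p_a=p$ for $a\ge1$ and $p_0=1-dp$. Consider the non-backtracking walk that follows colour $a$ by colour $b\ne a$ with probability $p_b/(1-p_a)$. Then $|E(\mathsf p)|^2$ is the probability that this walk, entering through the open edge at $i$, follows $\mathsf p$ and leaves through the open edge at $j$. Open edges have density at least $\delta$, so $\|E^R\|_2^2=2k(1-o_R(1))+o(n)$. As $\|E\|_2^2=2k+o(n)$ by \eqref{eq:ward}, the claim \eqref{eq:local} follows.

Let $\Delta_k^R$ be the sum of $\log|1-a_w|^2$ over the cycles with $|w|\le R$ created at step $k$. If a single short path $\mathsf p$ joins $x$ to $y$, the cycle created has weight $E(\mathsf p)$, and only $o(n)$ pairs are joined by several short paths. Summing over $k>\delta n$ and using \eqref{eq:local}, the martingale parts of $\sum\Delta_k$ and $\sum\Delta_k^R$ differ by $o_R(1)$ in $L^2$. Since $\E_kE_{xy}=0$, we may also replace $\sum\E_k\Delta_k$ by $\sum\E_k\varphi_0(E^R_{xy})$. The numbers of short paths of each type obey a law of large numbers. The predictable sums therefore converge to the limits of their expectations.

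Let $N_w^\delta$ count the cycles reading $w$ that are complete at level $\delta n$. These counts are asymptotically independent Poisson variables with means $m_w^\delta=(1-\delta)^{d(w)}/j_w$. Adding Lemma~\ref{lem:init}(d), we obtain, as $n\to\infty$ and then $R\to\infty$,
\[
\log Z-2(n-1)U+\sum_{k>\delta n}\Delta_k-\sum_{|w|\le R}(N_w^\delta-m_w^\delta)\log|1-a_w|^2-\sum_wm_w^\delta\varphi_0(a_w)\to0 .
\]
This holds in $L^1$, with bounds uniform in $z$, so we may integrate it against $\phi$.

\smallskip\emph{Step 4: conclusion.} Let $\delta\to0$. By Proposition~\ref{prop:field} and dominated convergence, replacing $N_w^\delta-m_w^\delta$ by $N_w^{(n)}-1/j_w$ causes an error whose limiting variance tends to zero. We have $\varphi_0(a)=-\sum_{j\ge2}2\Re a^j/j$. Applying \eqref{eq:transfer} with the letter $d$ damped by $1-\delta$,
\[
\sum_wm_w^\delta\varphi_0(a_w)\longrightarrow\sum_{j\ge2}\frac1j\log\mathfrak D\big((z/d)^j,(-\gamma^2)^j\big)\qquad\text{in }L^1_{\rm loc}.
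\]
Indeed, the terms $j\ge3$ converge uniformly, and the term $j=2$ is half the logarithm of a polynomial in $z,\bar z$ whose coefficients converge to those of a nonzero polynomial. The first bracket of \eqref{eq:decomp} supplies the term $j=1$, and Step 1 supplies the constant $\frac12$. Dividing by $2$ gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
By Green's formula, $\sum_if(\lambda_i)-n\int f\varrho_d=\frac1{2\pi}\Psi_n(\Delta f)$, which proves (i). Being simple means that $N_w^{(n)}=0$ for the words $a$ and $ab^{-1}$. This event has positive limiting probability, so \eqref{eq:main} persists under the conditioning, and (ii) follows.

The sum in \eqref{eq:main} is a function of the unlabelled digraph, because $a_w$ depends only on the orientations along the cycle. For $d\ge3$ the models (ii) and (iii) are contiguous \cite{Ja,MRRW}, so \eqref{eq:main} holds in model (iii) too. In that model, the numbers of short cycles with given orientation patterns converge to independent Poisson variables, by the usual factorial moment computation in the configuration model. The truncated sums thus converge in law for each $R$, and \eqref{eq:main} gives (iii).
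\end{proof}

\end{document}
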